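# The Ten Martini Problem for analytic potentials: all but countably many couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be any non-constant real-analytic function on the circle and let $\alpha$ be any irrational number. We prove that the Schrödinger operator with potential $\lambda v(x+n\alpha)$ has Cantor spectrum for all but countably many $\lambda$. This is optimal: for Diophantine $\alpha$, every bounded countable set of couplings is exceptional for some $v$. Energies with positive Lyapunov exponent were recently treated by Ge, Jitomirskaya and You. We treat the zero-exponent regime, by a rigidity theorem that holds for all bounded ergodic potentials. It also gives Cantor spectrum for multi-frequency operators at all but countably many small couplings.

## 1. Introduction

Let $T$ be an invertible ergodic transformation of a probability space $(X,\mathbb P)$, and let $V,v:X\to\mathbb R$ be bounded and measurable. On $\ell^2(\mathbb Z)$ consider
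$$(H_{\lambda,x}\psi)_n=\psi_{n+1}+\psi_{n-1}+(V+\lambda v)(T^nx)\,\psi_n .$$
The main case is $V=0$. Write $\Sigma_\lambda$ for the almost sure spectrum, $L(E,\lambda)$ for the Lyapunov exponent and $N(E,\lambda)$ for the integrated density of states. Put
$$Z_\lambda=\{E\in\mathbb R: L(E,\lambda)=0\}\subset\Sigma_\lambda .$$
In the quasi-periodic case, $X=\mathbb T^d$ and $Tx=x+\alpha$. The Ten Martini Problem for a one-frequency potential asks whether the spectrum is a Cantor set for every irrational $\alpha$.

### Known results

*The cosine.* Avila and Jitomirskaya [AJ1] solved the problem for the almost Mathieu operator. The dry version asks that every labelled gap be open. Liu and Yuan [LY] proved it for every irrational frequency at small coupling, Avila, You and Zhou [AYZ] at all non-critical couplings, and Borgnia and Faust [BF] at the critical coupling. Work of Avila, You and Zhou on the critical case is also reported in [GJY2].

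*General analytic potentials, $L>0$.* Goldstein and Schlag [GS] proved Cantor spectrum for almost every frequency. Ge, Jitomirskaya and You [GJY2] recently proved it for every irrational frequency; see also [HSY].

*General analytic potentials, $L=0$.* Here the statement can fail. Argentieri and Avila have announced small analytic potentials whose spectra contain intervals (see [GJY1, GJY2]). The best all-frequency result, [GJY1], covers Type I operators, those whose complexified Lyapunov exponent has slope one after its first turning point. Beyond this class, Cantor spectrum was known for special constructions and for unspecified generic or typical potentials, as in the small-coupling, Diophantine results of [E, P, AJ2]. These results do not apply to a prescribed family $\lambda v$.

### New results

**Theorem A.** *Let $\alpha$ be irrational and $V,v\in C^\omega(\mathbb T,\mathbb R)$, with $v$ non-constant. For each $\delta>0$ there are only finitely many $\lambda\in\mathbb R$ for which $\Sigma_\lambda$ contains an interval of length $\delta$. In particular, $\Sigma_\lambda$ is a Cantor set for all but countably many $\lambda$.*

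There is no arithmetic, smallness, genericity or acceleration hypothesis. The word "countably" cannot be improved.

**Theorem B.** *Let $\alpha\in\mathbb R^d$ be Diophantine, let $V=0$, and let $\Lambda\subset\mathbb R$ be bounded and countable. There is a non-constant $v\in C^\omega(\mathbb T^d,\mathbb R)$ such that $Z_\lambda$ contains an interval for every $\lambda\in\Lambda$.*

Examples with a single exceptional coupling are due to Argentieri and Avila. Theorem B shows that the exceptional couplings can even be dense in an interval.

Theorem A rests on the following rigidity theorem. For a nonempty open interval $I\subset(0,1)$ put
$$J_\lambda(I)=\{E\in\mathbb R:N(E,\lambda)\in I\},\qquad \Lambda_I=\{\lambda\in\mathbb R: J_\lambda(I)\subset Z_\lambda\}.$$

**Theorem C.** *For any ergodic system and any bounded $V,v$:*

1. *Either $\Lambda_I=\mathbb R$, or $\Lambda_I$ has no accumulation point in $\mathbb R$.*
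2. *If $\mathbb P(v=c)<|I|$ for every $c\in\mathbb R$, then $\Lambda_I$ is finite.*
3. *If the distribution of $v$ has no atoms, then for each $\delta>0$ the set $Z_\lambda$ contains an interval of length $\delta$ for only finitely many $\lambda$.*

The alternative $\Lambda_I=\mathbb R$ occurs for periodic potentials.

**Corollary D.** *Let $\alpha\in\mathbb R^d$ be Diophantine, let $V=0$, and let $v\in C^\omega(\mathbb T^d,\mathbb R)$ be non-constant. There is $\lambda_1>0$ such that $\Sigma_\lambda$ is a Cantor set for all but countably many $\lambda\in(-\lambda_1,\lambda_1)$.*

This applies, for instance, to $v=\sum_j2\cos2\pi x_j$. For $d\ge2$ a restriction on $\lambda$ is needed, since at large coupling the spectrum can be an interval [GSV].

Theorem A uses the preprint [GJY2] for the energies with $L>0$. The other three results do not depend on it. We do not decide whether a nonzero exceptional coupling can occur when $V=0$ and $v$ is a trigonometric polynomial.

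### Method

We study $L$ as a function of the two variables $(E,\lambda)$. If $\Lambda_I$ has an accumulation point, then $L$ vanishes on an open subset of $\mathbb R^2$. The main step shows that $N$ is constant along the edges of such a region, just as it is along the band edges of a periodic operator. The region therefore persists for all $\lambda$, which is impossible as $\lambda\to\infty$ unless $v$ has an atom.

Several ideas are borrowed. The use of Kotani's analytic continuation in this problem comes from [AJ1]. Lemma 1 is a variant of the Borchers–Vladimirov double cone theorem [Bo]. The auxiliary wave equation in Lemma 3 is the device behind the Jost–Lehmann–Dyson representation [Dy]. Lemma 5 follows Bernstein's argument for separately analytic functions. Theorem B is proved by a Newton scheme with counterterms, in the spirit of Moser.

## 2. Standard facts

Rescaling $\lambda$, we assume $|v|\le1$. Let $\mathbb H$ be the upper half-plane. General references for this section are [S, D].

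**(F1)** The function $L$ is nonnegative and plurisubharmonic on $\mathbb C^2$, invariant under complex conjugation, and at most $\log(C+|E|+|\lambda|)$.

**(F2)** The function $N$ is continuous on $\mathbb R^2$, and $\Sigma_\lambda$ is the support of $dN(\cdot,\lambda)$. In particular $\Sigma_\lambda$ has no isolated points. For real $\lambda$ the Thouless formula $L(E,\lambda)=\int\log|E-E'|\,dN(E',\lambda)$ holds. Hence $L(E\pm i\varepsilon,\lambda)\to L(E,\lambda)$ as $\varepsilon\downarrow0$, for every real $E$.

**(F3)** (Deift–Simon [DS].) If $(a,b)\subset Z_\lambda$, then
$$b-a\le 2\cos\pi N(a,\lambda)-2\cos\pi N(b,\lambda).$$

Put $z(x)=E-V(x)-\lambda v(x)$ and consider the Riccati equation
$$m(Tx)+\frac1{m(x)}=z(Tx).\tag{1}$$

**(F4)** If $(E,\lambda)\in\mathbb C^2$ and $m$ is a measurable solution of (1) with $\log|m|$ bounded, then
$$\big|\,\mathbb E\log|m|\,\big|=L(E,\lambda).$$

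Indeed, $\psi_0=1$ and $\psi_{n+1}=m(T^nx)\psi_n$ define a solution of $H\psi=E\psi$. Its growth rate is $\mathbb E\log|m|$ by Birkhoff's theorem, and is $\pm L$ by Oseledets' theorem. This is the essential use of ergodicity in the proof.

Let $\mathcal T^\pm=\{(E,\lambda):\pm\operatorname{Im}E>|\operatorname{Im}\lambda|\}$. On $\mathcal T^+$ we have $\inf_x\operatorname{Im}z>0$. So the Weyl solutions $\psi^\pm$, square summable at $\pm\infty$, exist. Their ratios are given by the usual convergent continued fractions, and $\mp\operatorname{Im}(\psi_1^\pm/\psi_0^\pm)>0$. Define
$$m(x;E,\lambda)=\frac{\psi^-_1}{\psi^-_0}(E,\lambda)\ \text{ on }\mathcal T^+,\qquad 
m(x;E,\lambda)=\overline{\frac{\psi^+_1}{\psi^+_0}(\bar E,\bar\lambda)}\ \text{ on }\mathcal T^-.$$
On both tubes $m$ is holomorphic, takes values in $\mathbb H$, and solves (1). Also $\log|m|$ is locally bounded, uniformly in $x$. Put
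$$w=\mathbb E\log m,\qquad\text{so that}\qquad 0<\operatorname{Im}w<\pi,\quad|\operatorname{Re}w|=L .$$
For real $\lambda$ we have $\operatorname{Re}w=\pm L$ on $\mathcal T^\pm$. For real $(E,\lambda)$ we have
$$w(E+i0,\lambda)=L(E,\lambda)+i\pi(1-N(E,\lambda)).\tag{2}$$

**(F5)** (Kotani [K], Simon [S].) Let $\lambda$ be real and suppose $L(\cdot,\lambda)=0$ almost everywhere on an open interval $J$. Then for almost every $x$ the function $m(x;\cdot,\lambda)$ extends to a holomorphic map $\mathbb C\setminus(\mathbb R\setminus J)\to\mathbb H$.

On a connected domain, a family of holomorphic functions with imaginary parts in $(0,\pi)$ is locally bounded as soon as it is bounded at one point. So in (F5), $w(\cdot,\lambda)$ also extends holomorphically across $J$.

## 3. Reduction to a statement about band edges

Let $\Omega$ be the interior in $\mathbb R^2$ of the set $\{(E,\lambda):L(E,\lambda)=0\}$.

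**Lemma 1.** *Let $J$ be an open interval and let $\lambda_n\to\lambda_*$ be distinct real numbers. If $L(\cdot,\lambda_n)=0$ almost everywhere on $J$ for each $n$, then $J\times\{\lambda_*\}\subset\Omega$.*

*Proof.* Let $[a,b]\subset J$, let $D$ be the open disc with diameter $(a,b)$, and put $p(E)=(E-a)(b-E)/(b-a)$. Then $|p(E)|=|\operatorname{Im}E|$ on $\partial D$.

Let $c_{j,n}(E)$ be the divided difference of $w(E,\cdot)$ at the nodes $\lambda_n,\dots,\lambda_{n+j}$. By (F5) it is holomorphic near $\overline D$.

For non-real $E$, the function $w(E,\cdot)$ is holomorphic in $|\operatorname{Im}\lambda|<|\operatorname{Im}E|$, and $|w|\le L+\pi$. Cauchy's estimate and the Hermite–Genocchi formula give $|c_{j,n}(E)|\le M|\operatorname{Im}E|^{-j}$ on $\overline D$, with $M$ independent of $j$ and $n$. The maximum principle, applied to $p^jc_{j,n}$, yields
$$|c_{j,n}|\le M|p|^{-j}\quad\text{on }D.$$

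As $n\to\infty$, $c_{j,n}$ converges on $D\setminus\mathbb R$ to $c_j=\partial_\lambda^jw(\cdot,\lambda_*)/j!$. By Montel's theorem, $c_j$ extends holomorphically to $D$ with the same bound. So for each $E_*\in(a,b)$, the series $\sum_j c_j(E)(\lambda-\lambda_*)^j$ is holomorphic on a bidisc $B\times B'$ centred at $(E_*,\lambda_*)$.

For real $\lambda$ close to $\lambda_*$, the sum equals $w(E,\lambda)$ when $|\operatorname{Im}E|>|\lambda-\lambda_*|$, and hence on all of $B\setminus\mathbb R$. Thus $\operatorname{Re}w$ is continuous across $B\cap\mathbb R$. Its limits from the two sides are $L$ and $-L$, so $L=0$ there. ∎

Fix $(E_*,\lambda_*)\in\Omega$. For $\lambda$ near $\lambda_*$, let $(g(\lambda),f(\lambda))$ be the component of $\{E:(E,\lambda)\in\Omega\}$ containing $E_*$. The function $f$ is lower semicontinuous because $\Omega$ is open, and upper semicontinuous by Lemma 1. So $f$ is continuous, and likewise $g$.

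**Proposition 2.** *The functions $N(f(\lambda),\lambda)$ and $N(g(\lambda),\lambda)$ are constant near $\lambda_*$.*

We prove this in Sections 4–6. First we deduce the main results.

*Proof of Theorem C.* (1) Let $S=\{\lambda:J_\lambda(I)\times\{\lambda\}\subset\Omega\}$, a subset of $\Lambda_I$.

Suppose distinct points $\lambda_n\in\Lambda_I$ converge to $\lambda_*$. By continuity of $N$, each compact subinterval of $J_{\lambda_*}(I)$ lies in $J_{\lambda_n}(I)$ for large $n$. Lemma 1 gives $\lambda_*\in S$. So $S$ contains all accumulation points of $\Lambda_I$, and in particular $S$ is closed.

Now let $\lambda_*\in S$ and choose $E_*\in J_{\lambda_*}(I)$. The inclusion
$$I\subset\big(N(g(\lambda),\lambda),\,N(f(\lambda),\lambda)\big)$$
holds at $\lambda_*$. By Proposition 2 it holds for nearby $\lambda$, and then $J_\lambda(I)\subset(g(\lambda),f(\lambda))$. So $S$ is open. Hence $S$ is empty or equal to $\mathbb R$, which proves (1).

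(2) If $\lambda\in\Lambda_I$, then $|J_\lambda(I)|\le4$ by (F3). The operator $H_{\lambda,x}$ differs from multiplication by $\lambda v(T^nx)$ by an operator of norm at most $2+\|V\|_\infty$. By the min–max principle, there is an interval $J'_\lambda$ of length at most $8+2\|V\|_\infty$ with $\mathbb P(\lambda v\in J'_\lambda)\ge|I|$.

If $\Lambda_I$ were unbounded, a sequence of the intervals $\lambda^{-1}J'_\lambda$ would shrink to a point $c$ with $\mathbb P(v=c)\ge|I|$. So $\Lambda_I$ is bounded, and it is finite by (1).

(3) By (F3), $N$ increases by at least $\delta/2\pi$ across an interval of length $\delta$ in $Z_\lambda$. Fix an integer $n>4\pi/\delta$. Then $\lambda\in\Lambda_I$ for one of the $n$ intervals $I=(j/n,(j+1)/n)$. Apply (2). ∎

*Proof of Theorem A.* Level sets of a non-constant real-analytic function have measure zero, so Theorem C(3) applies. It remains to show that every open interval $J\subset\Sigma_\lambda$ lies in $Z_\lambda$. This is clear if $V+\lambda v$ is constant.

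Otherwise, let $\mathcal O=\{E\in\mathbb R:L(E,\lambda)>0\}$. This set is open, since $L$ is continuous in $E$ [BJ]. Theorem 1.1 of [GJY2] states that for every non-constant analytic potential on $\mathbb T$ and every irrational frequency, $\Sigma\cap\overline{\mathcal O}$ is empty or a Cantor set. So the open set $J\cap\mathcal O$ is empty. ∎

*Proof of Corollary D.* For Diophantine $\alpha$, analytic $v$ and small $|\lambda|$, one has $\Sigma_\lambda=Z_\lambda$. This is Eliasson's theorem [E]; see [HA] for the discrete case. Apply Theorem C(3). ∎

## 4. Regularity of an edge

Replacing $(E,V,v)$ by $(-E,-V,-v)$ exchanges upper and lower edges and replaces $N$ by $1-N$. So it suffices to treat $f$. Put
$$\theta(\lambda)=N(f(\lambda),\lambda).$$
We shall show that $\theta$ is absolutely continuous and that $\theta'=0$ almost everywhere.

By continuity there are $\rho>0$, $E_0\in\mathbb R$ and a bounded open interval $U\ni\lambda_*$ on which
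$$f-g\ge4\rho,\qquad \rho\le R:=f-E_0\le2\rho .$$

**Lemma 3.** *The function $f(\lambda)-\lambda^2/(2\rho)$ is concave on $U$.*

*Proof.* On $\mathbb R^2$, $L$ is the real part of the boundary value of $w$, which is holomorphic and of logarithmic growth in the tube $\mathcal T^+$. Hence the Fourier transform $\widehat L(\xi,\eta)$ is supported in $\{|\eta|\le|\xi|\}$.

Choose a smooth function $\chi$ equal to $1$ on $[-1,\infty)$ and to $0$ on $(-\infty,-2]$. Define $W(E,\lambda,\sigma)$ through its Fourier transform in the first two variables:
$$\widehat W(\xi,\eta,\sigma)=\chi(\xi^2-\eta^2)\cos\big(\sigma\sqrt{\xi^2-\eta^2}\big)\,\widehat L(\xi,\eta).$$
The multiplier is smooth, and its derivatives are polynomially bounded, locally uniformly in $\sigma$. So $W$ is a smooth even function of $\sigma$ with values in tempered distributions, and
$$W_{EE}=W_{\lambda\lambda}+W_{\sigma\sigma},\qquad W|_{\sigma=0}=L,\qquad W_\sigma|_{\sigma=0}=0 .$$
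By Holmgren's theorem, $W$ vanishes near $\Omega\times\{0\}$.

We use the global form of that theorem [H, Theorem 8.6.8]. Let $X_1\subset X_2$ be open convex sets such that every characteristic plane meeting $X_2$ also meets $X_1$. Then a distribution solution on $X_2$ that vanishes on $X_1$ vanishes on $X_2$.

Consider the double cone
$$\mathcal K(\lambda,r)=\{(E,y)\in\mathbb R\times\mathbb R^2:|E-E_0|+|y-(\lambda,0)|<r\}.$$
Every characteristic plane that meets it meets both its axis $\{y=(\lambda,0)\}$ and its equatorial disc $\{E=E_0\}$. Apply the theorem to slightly smaller cones. It follows that a solution vanishing near the axis, or near the equatorial disc, vanishes in the whole double cone.

For $\lambda\in U$, the axis of $\mathcal K(\lambda,R(\lambda))$ lies in $\Omega\times\{0\}$. So $W$ vanishes on this cone. Now let $\lambda=t\lambda_1+(1-t)\lambda_2$ with $\lambda_1,\lambda_2\in U$ and $0<t<1$, and put
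$$r^2=\lambda^2+t\big(R(\lambda_1)^2-\lambda_1^2\big)+(1-t)\big(R(\lambda_2)^2-\lambda_2^2\big).$$
We claim that $R(\lambda)^2\ge r^2$. We may assume $r^2>0$.

The function $|y-(\lambda,0)|^2-r^2$ is a convex combination of the two functions $|y-(\lambda_i,0)|^2-R(\lambda_i)^2$. So the equatorial disc of $\mathcal K(\lambda,r)$ is covered by those of the cones $\mathcal K(\lambda_i,R(\lambda_i))$. Hence $W=0$ on $\mathcal K(\lambda,r)$, and $L=0$ almost everywhere on its section $\sigma=0$. By Fubini's theorem and Lemma 1, this section lies in $\Omega$. This proves the claim.

Thus $R^2-\lambda^2$ is concave. Combine this with the inequality
$$R(\lambda)\le R(\lambda_0)+\frac{R(\lambda)^2-R(\lambda_0)^2}{2R(\lambda_0)}.$$
For each $\lambda_0\in U$ we obtain a number $b$ with $f(\lambda)\le f(\lambda_0)+b(\lambda-\lambda_0)+(\lambda-\lambda_0)^2/(2\rho)$ on $U$. The lemma follows. ∎

After shrinking $U$, we may assume that $f'$ is bounded and that $f''$ is a finite measure on $U$.

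**Lemma 4.** *For $\lambda\in U$ and $0<t\le\rho$,*
$$0\le\theta(\lambda)-N(f(\lambda)-t,\lambda)\le C\sqrt t,$$
*where $C$ depends only on $\rho$. Moreover, the following limit exists:*
$$A(\lambda)=\lim_{t\downarrow0}t^{-1/2}\big(\theta(\lambda)-N(f(\lambda)-t,\lambda)\big).\tag{3}$$

*Proof.* Put $J=(a,b)=(f(\lambda)-3\rho,f(\lambda))$. The Stieltjes transform $G=-\partial_Ew$ of $dN$ maps $\mathbb H$ to $\mathbb H$. It is analytic on $J$, where it equals $i\pi n$ with $n=\partial_EN$. By reflection it maps $\mathbb C\setminus(\mathbb R\setminus J)$ into $\mathbb H$.

The function $i\sqrt{(E-a)/(b-E)}$ maps the same domain conformally onto $\mathbb H$. The Schwarz–Pick lemma therefore gives
$$\Big|\frac{n'(E)}{n(E)}\Big|\le\frac12\Big(\frac1{E-a}+\frac1{b-E}\Big),\qquad E\in J.$$
So $n(E)\sqrt{(b-E)/(E-a)}$ is nonincreasing. Also $n\le1/\rho$ at some point of the middle third of $J$. Hence $n(E)\sqrt{b-E}$ is at most $\sqrt{6/\rho}$ on the last third, and it has a limit as $E\uparrow b$. Now integrate. ∎

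## 5. Continuation near an edge, and absolute continuity

Fix an open interval $U'\ni\lambda_*$ with closure in $U$, and fix $\delta\in(0,1)$ with $3\delta^2\le\rho$. Choose $K_0\ge1$ so large that
$$\delta/\sqrt{K_0}<\operatorname{dist}(U',\partial U),\qquad 1+\sup|f'|\le\delta\sqrt{K_0}.$$
At points $\lambda_0\in U'$ where $f$ is differentiable, put
$$K(\lambda_0)=\max\Big\{K_0,\ \sup_{\lambda\in U\setminus\{\lambda_0\}}\frac{|f(\lambda)-f(\lambda_0)-f'(\lambda_0)(\lambda-\lambda_0)|}{(\lambda-\lambda_0)^2}\Big\}.$$
The supremum is at most a constant times the Hardy–Littlewood maximal function of the finite measure $|f''|$. The weak type $(1,1)$ inequality gives
$$\sqrt K\in L^1(U').\tag{4}$$

Fix $\lambda_0\in U'$ with $K=K(\lambda_0)<\infty$. In this section, the constants $C$ and $c$ do not depend on $\lambda_0$. Introduce coordinates $\Psi(\zeta,s)=(E,\lambda)$ on $\mathbb C^2$ by
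$$\lambda=\lambda(s)=\lambda_0+\frac{\delta s}{\sqrt K},\qquad E=f(\lambda_0)+f'(\lambda_0)(\lambda-\lambda_0)+\delta^2(\zeta-s^2).$$
For real $|s|\le1$, the graph of $f$ becomes a graph $\zeta=\varphi(s)$, where
$$0\le\varphi(s)\le2s^2,\qquad f(\lambda(s))-E=\delta^2(\varphi(s)-\zeta).\tag{5}$$
In particular $\Psi([-1,0)\times[-1,1])\subset\Omega$. For $|\operatorname{Re}s|\le2$ we also have
$$\operatorname{Im}E-|\operatorname{Im}\lambda|\ge\delta^2(\operatorname{Im}\zeta-5|\operatorname{Im}s|).\tag{6}$$

The plurisubharmonic function $\ell=L\circ\Psi$ is at most $C$ on the unit bidisc, and it vanishes on $[-1,0)\times[-1,1]$. For real $s$, the two-constants theorem in the unit disc slit along $(-1,0]$ gives $\ell(\zeta,s)\le C\sqrt{|\zeta|}$. Apply the two-constants theorem again, now in $s$, on the upper and lower half-discs. For $|s|\le1/2$ we get
$$\ell(\zeta,s)\le C\big(\sqrt{|\zeta|}+|\operatorname{Im}s|\big)\qquad(|\zeta|<1),\tag{7}$$
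$$\ell(\zeta,s)\le C|\operatorname{Im}s|\qquad(-1<\zeta<0).\tag{8}$$

For $c>0$ define the connected open sets
$$\mathcal D_\infty=\{(\zeta,s):\zeta\notin[0,\infty),\ |\operatorname{Im}s|<c\operatorname{Re}\sqrt{-\zeta}\},\qquad \mathcal D=\mathcal D_\infty\cap\{|\zeta|,|s|<\tfrac12\}.$$

**Lemma 5.** *For some absolute constant $c\in(0,1]$ there is a holomorphic function $\widetilde w$ on $\mathcal D$ with*
$$0<\operatorname{Im}\widetilde w<\pi,\qquad |\operatorname{Re}\widetilde w|=\ell,$$
*which equals $w\circ\Psi$ when $s$ is real and $\operatorname{Im}\zeta>0$. In particular, $\widetilde w=i\pi(1-N\circ\Psi)$ at the real points of $\mathcal D$.*

*Proof.* Let $D$ be the unit disc slit along $[0,1)$, and put
$$F=\frac{m-i}{m+i}\circ\Psi .$$
By (F5), for almost every $x$ and all rational $s\in[-1,1]$, the function $F(\cdot,s)$ is holomorphic on $D$ with $|F|<1$. For non-real $\zeta$, $F$ is continuous in $s$. By Montel's theorem and the maximum principle, the same conclusion holds for every $s\in[-1,1]$, and $F$ is continuous on $D\times[-1,1]$.

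Let $c_j(\zeta)$ be the coefficients of $F(\zeta,\cdot)$ in the Chebyshev polynomials $\mathsf T_j$. They are holomorphic on $D$ and bounded by $2$.

Let $B=\{|\zeta-i/2|\le1/4\}$. By (6), for $\zeta\in B$ the function $F(\zeta,\cdot)$ is holomorphic and bounded by $1$ inside a fixed ellipse with foci $\pm1$. So $|c_j|\le2e^{-c_1j}$ on $B$, with an absolute constant $c_1>0$. By the two-constants theorem,
$$|c_j(\zeta)|\le2e^{-c_1j\,\omega(\zeta)},$$
where $\omega$ is the harmonic measure of $B$ in $D\setminus B$, set equal to $1$ on $B$.

In the variable $\sqrt{-\zeta}$ the domain $D$ is a half-disc. Hopf's lemma then gives $\omega(\zeta)\ge c_2\operatorname{Re}\sqrt{-\zeta}$ for $|\zeta|\le1/2$. Also $|\mathsf T_j(s)|\le e^{2j|\operatorname{Im}s|}$ for $|s|\le1/2$. So for $c=\min(1,c_1c_2/2)$, the series $\sum_j c_j(\zeta)\mathsf T_j(s)$ extends $F$ holomorphically to $\mathcal D$.

The resulting bound at each point of $\mathcal D$ does not depend on $F$. It applies equally to every power $F^n$, so $|F|\le1$ on $\mathcal D$. The slices of $\mathcal D$ with $\zeta$ fixed are convex and contain a real segment, on which $|F|<1$. So $|F|<1$ on $\mathcal D$ by the maximum principle.

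Thus $m\circ\Psi$ extends to a holomorphic map $\mathcal D\to\mathbb H$, measurable in $x$. Equation (1) persists by the identity theorem in $s$. By the remark after (F5), $\log m$ is locally bounded on $\mathcal D$, uniformly in $x$. Put $\widetilde w=\mathbb E\log m$ and apply (F4) and (2). ∎

**Lemma 6.** *The function $\theta$ is absolutely continuous on $U'$.*

*Proof.* By (8), Lemma 5 and the Cauchy–Riemann equations, $|\partial_s\widetilde w|\le C$ at the real points of $\mathcal D$. Integrate in $s$ and let $\zeta\uparrow0$. This gives
$$|N\circ\Psi(0,s)-\theta(\lambda_0)|\le C|s|\qquad(-\tfrac12<s<\tfrac12).$$
By Lemma 4 and (5), also $|\theta(\lambda(s))-N\circ\Psi(0,s)|\le C|s|$. Therefore
$$|\theta(\lambda)-\theta(\lambda_0)|\le C\sqrt{K(\lambda_0)}\,|\lambda-\lambda_0|\qquad(\lambda\in U').$$
The range $|s|\ge1/2$ is covered because $0\le\theta\le1$.

So for $\lambda_1<\lambda_2$ in $U'$ and almost every $\lambda_0$ between them,
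$$|\theta(\lambda_2)-\theta(\lambda_1)|\le C\sqrt{K(\lambda_0)}\,(\lambda_2-\lambda_1).$$
Averaging over $\lambda_0$ bounds the left side by $C\int_{\lambda_1}^{\lambda_2}\sqrt K$. Now use (4). ∎

## 6. The derivative of $\theta$ vanishes

By Lemmas 3, 4 and 6 and Egorov's theorem, almost every $\lambda_0\in U'$ has the following properties:

- $K(\lambda_0)<\infty$, and $f$ has a second-order Taylor expansion at $\lambda_0$;
- $\theta'(\lambda_0)$ exists;
- $\lambda_0$ is a density point of a compact set $P$ on which the convergence in (3) is uniform, so that $A|_P$ is continuous.

Fix such a point. We prove that $\theta'(\lambda_0)=0$. Together with Lemma 6, this proves Proposition 2.

### Step 1. Rescaling

We have $\varphi(s)=\kappa s^2+o(s^2)$ with $0\le\kappa\le2$. For $0<r\le1/2$ put
$$w_r(\zeta,s)=\frac{\widetilde w(r^2\zeta,rs)-i\pi(1-\theta(\lambda_0))}{r},\qquad \ell_r(\zeta,s)=\frac{\ell(r^2\zeta,rs)}r .$$
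As $r\to0$, the domains of the $w_r$ exhaust $\mathcal D_\infty$. We have $|\operatorname{Re}w_r|=\ell_r$. By (7), the $\ell_r$ are uniformly bounded on each compact subset of $\mathbb C^2$.

Let $\zeta<0$ and $s$ be real. Since $\lambda_0$ is a density point of $P$, there are real $s_r\to s$ with $\lambda(rs_r)\in P$. Write
$$\theta(\lambda_0)-N(E,\lambda)=\big(\theta(\lambda_0)-\theta(\lambda)\big)+\big(\theta(\lambda)-N(E,\lambda)\big)$$
and use (3) and (5). We obtain
$$w_r(\zeta,s_r)\to ia\sqrt{\kappa s^2-\zeta}-i\gamma s,\qquad a=\pi\delta A(\lambda_0)\ge0,\quad \gamma=\frac{\pi\delta\,\theta'(\lambda_0)}{\sqrt K}.$$
Since their real parts are locally bounded, the $w_r$ form a normal family. The real points are a set of uniqueness in $\mathcal D_\infty$. So $w_r\to w_\infty$ locally uniformly on $\mathcal D_\infty$, where
$$(w_\infty+i\gamma s)^2=a^2(\zeta-\kappa s^2).\tag{9}$$

Suppose, for a contradiction, that $\gamma\ne0$. Choose $\beta=\pm c/4$ so that $b:=-\beta\gamma>0$.

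### Step 2. A lower bound on tilted lines

Since $\operatorname{Re}\sqrt{-\zeta}\ge|\operatorname{Im}\zeta|/(2\sqrt{|\zeta|})$, each $w_r$ is defined on the convex wedge
$$\mathcal W=\{|\zeta|<1,\ |s|<1,\ 2|\operatorname{Im}s|<c\operatorname{Im}\zeta\}.$$
There $w_r$ is bounded, $|\operatorname{Re}w_r|\le C$ uniformly in $r$, and $\operatorname{Re}w_r\ge0$ when $s$ is real. We claim that for real $\zeta',s'$ with $|\zeta'|,|s'|\le1/8$,
$$\operatorname{Re}w_r(\zeta'+t,s'+\beta t)\ge-C\operatorname{Im}t\qquad(t\in\mathbb H,\ |t|\le\tfrac12),\tag{10}$$
uniformly in $r$.

To see this, average $w_r$ over small real translations, using a smooth probability density on $\mathbb R^2$. The average is holomorphic on a slightly smaller convex wedge and has bounded derivatives there. So it extends continuously to the closure. Its real part is nonnegative at real points, as one sees by approaching them with $s$ real.

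Restrict the average to the half-disc $\{t\in\mathbb H:|t|<3/4\}$ of the line in (10). Its real part is at least $0$ on the diameter and at least $-C$ on the arc. The two-constants theorem gives (10) for the average. Shrinking the support of the density proves (10).

### Step 3. The case $a>0$

Restrict to the line $(\zeta,s)=(t,\beta t)$, with $t$ near $1/4$. For $\operatorname{Im}t>0$, (9) gives
$$\operatorname{Re}w_\infty=\pm a\operatorname{Re}\sqrt{t-\kappa\beta^2t^2}-b\operatorname{Im}t .$$
By (10) the sign is $+$. The functions $\ell_r(t,\beta t)$ are subharmonic, uniformly bounded and symmetric under $t\mapsto\bar t$. Near $t=1/4$ they therefore converge almost everywhere to
$$a\operatorname{Re}\sqrt{t-\kappa\beta^2t^2}-b|\operatorname{Im}t| .$$
This limit must have nonnegative distributional Laplacian. But its Laplacian is $-2b$ times length measure on the real axis. This is a contradiction.

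### Step 4. The case $a=0$

Now $w_\infty=-i\gamma s$. Since $(f(\lambda_0),\lambda_0)\notin\Omega$, there are real points $(\zeta_r,s_r)\to(0,0)$ with $\ell_r(\zeta_r,s_r)>0$. For $|t|<3/4$ put
$$p_r(t)=\ell_r(\zeta_r+t,s_r+\beta t),\qquad 
u_r(t)=\begin{cases}\operatorname{Re}w_r(\zeta_r+t,s_r+\beta t),&\operatorname{Im}t>0,\\ p_r(t),&\operatorname{Im}t=0.\end{cases}$$
The function $p_r$ is subharmonic and symmetric, and $p_r(0)>0$. The function $u_r$ satisfies $|u_r|=p_r$. It is harmonic for $\operatorname{Im}t>0$ and upper semicontinuous up to the real axis.

On compact subsets of the open upper half-disc, $u_r\to-b\operatorname{Im}t$ uniformly. Hence $p_r\to b|\operatorname{Im}t|$ boundedly almost everywhere. The sub-mean value inequality on small discs then gives $p_r\le b|\operatorname{Im}t|+o(1)$, uniformly for $|t|\le1/2$. Use this bound near the real axis and the uniform convergence away from it. We get
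$$u_r(t)\le-b\operatorname{Im}t+o(1)\quad\text{uniformly for }|t|\le\tfrac12,\ \operatorname{Im}t\ge0 .$$

Put $\varepsilon=\min(b/4,1/2)$ and $h(t)=\operatorname{Re}(t^2)-\frac b2\operatorname{Im}t$. On the upper arc $|t|=\varepsilon$, writing $t=t_1+it_2$, we have
$$u_r-h\le-\tfrac b2t_2-t_1^2+t_2^2+o(1)\le-\varepsilon^2+o(1).$$
Fix $r$ so small that this is negative.

Since $(u_r-h)(0)>0$, the function $u_r-h$ has a positive maximum $M$ on the closed upper half-disc of radius $\varepsilon$. By the maximum principle, it is attained at a real point $t_0\in(-\varepsilon,\varepsilon)$. There $p_r(t_0)=M+t_0^2>0$.

Near $t_0$ we have $u_r\le M+h$. By (10) we also have $-u_r\le C\operatorname{Im}t\le M+h$. By symmetry, it follows that on a full neighbourhood of $t_0$,
$$p_r(t)\le M+\operatorname{Re}(t^2)-\tfrac b2|\operatorname{Im}t|,$$
with equality at $t_0$. So the mean of $p_r$ over a small circle about $t_0$ is strictly less than $p_r(t_0)$. This contradicts subharmonicity.

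Both cases are impossible, so $\gamma=0$. This completes the proof of Proposition 2, and with it the proofs of Theorems A and C and Corollary D. ∎

## 7. Proof of Theorem B

The notation of Sections 4–6 is not used here. Write $\|\cdot\|_{\mathbb T}$ for the distance to $\mathbb Z$ and $|k|$ for the $\ell^1$ norm on $\mathbb Z^d$.

The coupling $0$ is trivial. After rescaling and enlarging $\Lambda$, we may assume that $\Lambda=\{\lambda_j\}_{j\ge1}\subset[-1,1]\setminus\{0\}$.

Take $\tau>d$ and $\gamma>0$ with $\|k\cdot\alpha\|_{\mathbb T}\ge\gamma|k|^{-\tau}$ for $k\neq0$. If $\gamma$ is small, a positive measure set of $\theta\in(\frac3{32},\frac5{32})$ satisfies
$$\|2\theta+k\cdot\alpha\|_{\mathbb T}\ge\gamma(1+|k|)^{-\tau}\quad\text{for all }k\in\mathbb Z^d.\tag{11}$$
Choose a strictly monotone sequence $\theta_j$ in this set.

### Domains and norms

For small $\varepsilon>0$ put
$$\varepsilon_n=\varepsilon^{(3/2)^n},\qquad r_n=\varepsilon_n^{1/20},\qquad h_n=1+2^{-n}.$$
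The constants below do not depend on $\varepsilon$, $n$ or $j$.

Choose $n_j$ so large that $r_{n_j}\le|\lambda_j|$ and the complex discs $D(\theta_j,r_{n_j})$ are pairwise disjoint. At stage $n$, call $j$ *active* if $n\ge n_j$. Attach to $j$ the disc centred at $\theta_j$ whose radius is $(r_{n_j}+r_n)/2$ if $j$ is active, and $r_n$ otherwise.

Let $U_n$ be the abstract disjoint union of these discs. We regard $\lambda$ as the function on $U_n$ that equals $\lambda_j$ on the $j$th disc. Obtain $U_n'$ from $U_n$ by reducing every radius by $r_n/8$. The radii of $U_{n+1}$ are smaller than those of $U_n'$ by at least another $r_n/8$.

For $F(t,x)=\sum_kF_k(t)e^{2\pi ik\cdot x}$ with holomorphic coefficients, we use the Banach algebra norm
$$\|F\|_{U,h}=\sum_k\sup_U|F_k|\,e^{2\pi h|k|}.$$

### The induction

We construct a real potential $v_n(x)$ and holomorphic functions $E_n(t)$ and $y_n(t,x)$. Suppressing $t$, put
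$$m_n(x)=e^{2\pi it+y_n(x+\alpha)-y_n(x)},\qquad e_n(x)=m_n(x)+\frac1{m_n(x-\alpha)}+\lambda v_n(x)-E_n .$$
We maintain the bounds $\|y_n\|_{U_n,h_n}\le1/20$ and $\|e_n\|_{U_n,h_n}\le\varepsilon_n$.

Choose $k_0\ne0$ with $\|k_0\cdot\alpha\|_{\mathbb T}<1/8$. Start with $y_0=0$ and $E_0=2\cos2\pi t$, and let $v_0$ be a multiple of $\cos(2\pi k_0\cdot x)$ of norm $\varepsilon$.

At stage $n$ put $p=e^{2y_n}$, so that $\|p-1\|\le1/8$. We replace $v_n$ by $v_{n+1}=v_n+\nu$ and $m_n$ by $m_n+g/p$. The linearized equation for removing the error is
$$g(x)-e^{-4\pi it}g(x-\alpha)=-Q(x),\qquad Q=p\,(e_n+\lambda\nu).$$
In Fourier coefficients it reads
$$\big(1-e^{-2\pi i(2t+k\cdot\alpha)}\big)\,g_k(t)=-Q_k(t).\tag{12}$$

*Choice of $\nu$.* Call $k$ *resonant* if the divisor in (12) vanishes at a point $t_k$ of an active disc. Active discs are disjoint and lie in $|t-\frac18|<\frac1{16}$. So $t_k$ is unique, and $k\cdot\alpha\in(-\frac38,-\frac18)$ modulo $1$. In particular $k$ and $-k$ are never both resonant, and $0,\pm k_0$ are never resonant.

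Define a real-linear operator of norm at most $2$ by
$$\Pi F=\sum_{k\text{ resonant}}\Big(F_k(t_k)e^{2\pi ik\cdot x}+\overline{F_k(t_k)}e^{-2\pi ik\cdot x}\Big).$$
It uses only the active discs, on which $|\lambda|\ge r_n$. By the contraction principle, the equation
$$\nu=-\Pi(pe_n/\lambda)-\Pi\big((p-1)\nu\big)$$
has a real solution $\nu(x)$ of norm at most $C\varepsilon_n/r_n$. Since $\Pi\nu=\nu$, we get $Q_k(t_k)=0$ for every resonant $k$. Also $\|Q\|_{U_n,h_n}\le C\varepsilon_n/r_n$.

*Choice of $g$.* On active discs, solve (12) for all $k$. Every zero of the divisor inside the disc is cancelled by a zero of $Q_k$. So Cauchy's estimate gives $|g_k|\le Cr_n^{-1}\sup|Q_k|$ on the reduced discs.

On inactive discs, solve (12) when $1+|k|\le(\gamma/(4r_n))^{1/\tau}$. For these $k$ the divisor has modulus at least $cr_n$, by (11). For the other $k$ put $g_k=0$. The omitted part of $Q$, measured with $h_{n+1}$, has norm at most
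$$C\varepsilon_nr_n^{-1}\exp\big(-c2^{-n}r_n^{-1/\tau}\big)\le\varepsilon_n^2 ,$$
for all $n$, provided $\varepsilon$ is small.

Thus $\|g\|_{U_n',h_n}\le C\varepsilon_nr_n^{-2}$. The new error consists of the omitted part divided by $p$, together with a remainder quadratic in $g$. Its norm on $(U_n',h_{n+1})$ is at most $C\varepsilon_n^2r_n^{-4}\le\varepsilon_{n+1}$.

*Restoring the form of $m_n$.* By the Diophantine condition we can write
$$\log\Big(1+\frac g{pm_n}\Big)=2\pi i\phi(t)+\eta(x+\alpha)-\eta(x),$$
with $|\phi|\le Cr_n^{18}$ on $U_n'$ and $\|\eta\|_{U_n',h_{n+1}}\le C2^{n\tau}r_n^{18}$.

By Cauchy's estimate and the contraction principle, the map $t\mapsto t+\phi(t)$ has a holomorphic right inverse $\sigma_n:U_{n+1}\to U_n'$, defined disc by disc, with $|\sigma_n'-1|\le Cr_n^{17}$. Put
$$y_{n+1}=(y_n+\eta)\circ\sigma_n,\qquad E_{n+1}=E_n\circ\sigma_n .$$
Then $m_{n+1}=(m_n+g/p)\circ\sigma_n$. Composition does not increase our norms, and $\sum_nC2^{n\tau}r_n^{18}<1/20$ for small $\varepsilon$. This closes the induction.

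### The limit

The $v_n$ converge to a real-analytic function $v$. It is non-constant, because its $k_0$th Fourier coefficient was never changed.

Fix $j$. The disc $D_j=D(\theta_j,r_{n_j}/2)$ lies in the $j$th disc of every $U_n$. By Montel's theorem, a subsequence of $(y_n,E_n)$ converges there to a pair $(y,E)$ with zero error. Since $E_n=2\cos(2\pi\,\sigma_0\circ\dots\circ\sigma_{n-1})$, the derivatives $E_n'$ are bounded away from zero. So $E$ is non-constant.

For real $t\in D_j$, the sequence
$$\psi_n=e^{2\pi int+y(t,x+n\alpha)}$$
is a nonzero bounded solution of $H_{\lambda_j,x}\psi=E(t)\psi$. Hence $E(t)$ lies in the spectrum, and in particular it is real. By (F4), $L(E(t),\lambda_j)=0$. So $Z_{\lambda_j}$ contains the nondegenerate interval $E(D_j\cap\mathbb R)$. ∎
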